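\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\A{{\mathbb A}}\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\ba{{\mathbf a}}\def\bb{{\mathbf b}}\def\bc{{\mathbf c}}\def\bff{{\mathbf f}}
\def\bm{{\mathbf m}}\def\bt{{\mathbf t}}\def\bu{{\mathbf u}}\def\bv{{\mathbf v}}
\def\bw{{\mathbf w}}\def\bx{{\mathbf x}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\bG{{\mathbf G}}\def\balp{{\boldsymbol\alpha}}\def\bbet{{\boldsymbol\beta}}
\def\eps{\varepsilon}
\def\rk{\operatorname{rk}}\def\meas{\operatorname{meas}}

\begin{document}
\title[Bihomogeneous forms]{Bihomogeneous forms in almost polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

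\begin{abstract}
We prove the Hasse principle and weak approximation for general systems of $R$ forms of bidegree $(d_1,d_2)$ in $n_1+n_2$ variables. For $d_2\geq 3$ we allow the whole Fano range $n_2>Rd_2$, and we need only $n_1\geq d_1^{C\log\log 3d_1}$, with $C$ independent of $d_1$. Differencing methods require exponentially many variables. The main step is to show that the values of a non-singular system of forms in this many variables almost always avoid any given set whose density is a small power of the size of the values.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a system of forms is how many variables it must have before local solubility implies rational solubility. For general forms the answer given by Birch's method \cite{Bir} is exponential in the degree, because every differencing step halves the saving in the exponential sums. Schindler \cite{Sch1} showed that one step can be spared if the forms are bihomogeneous. In this paper we make the dependence on one of the two degrees almost polynomial. At the same time, the other group of variables may be as small as the Fano condition permits.

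Let $\bx=(x_1,\ldots,x_{n_1})$ and $\by=(y_1,\ldots,y_{n_2})$, and let $F_1,\ldots,F_R\in\Z[\bx,\by]$ be forms of bidegree $(d_1,d_2)$. They define a subscheme $X$ of $\P^{n_1-1}\times\P^{n_2-1}$. We denote by $X^\circ$ the open subset of $X$ where their Jacobian matrix has rank $R$. Write
\begin{equation}\label{coef}
F_i(\bx;\by)=\sum_{I}G_{i,I}(\bx)\,\by^I,
\end{equation}
where $\by^I$ runs over the $K=\binom{n_2+d_2-1}{d_2}$ monomials of degree $d_2$. For any system $\bG$ of $r$ forms, let $V^*(\bG)$ be Birch's singular locus, that is, the complex affine variety on which the Jacobian matrix of $\bG$ has rank less than $r$.

\begin{theorem}\label{main}
Let $R\geq1$, $d_2\geq 2$ and $n_2>\max\{Rd_2,2R+1\}$. There is a constant $C=C(R,d_2,n_2)$ with the following property. Let $d_1\geq2$, and assume that the system $\bG=(G_{i,I})$ of $RK$ forms in \eqref{coef} satisfies
\[
n_1-\dim V^*(\bG)\geq d_1^{\,C\log\log 3d_1}.
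\]
Assume further that

i) $X^\circ(\Q_p)$ is non-empty for every prime $p$, and

ii) $X^\circ(\R)$ is non-empty.

\noindent Then $X^\circ(\Q)$ is dense in $X^\circ(\R)\times\prod_pX^\circ(\Q_p)$. Moreover, the vectors $\bx\in\Z^{n_1}$ that lie under a rational point of $X^\circ$ have positive lower density.
\end{theorem}

If the $G_{i,I}$ define a smooth complete intersection, then $V^*(\bG)$ meets their common zero set only at the origin, so $\dim V^*(\bG)\leq RK$. The hypothesis therefore holds on a non-empty Zariski open set of systems $F_1,\ldots,F_R$ once $n_1\geq d_1^{C\log\log 3d_1}+RK$. For $d_2\geq3$ the condition on $n_2$ reads $n_2>Rd_2$, which is necessary for $X$ to be Fano. For example, the theorem applies to cubic surface bundles of bidegree $(d_1,3)$ in $\P^{n_1-1}\times\P^3$.

For $d_1,d_2\geq2$ the hypothesis of \cite[Theorem 1.1]{Sch1} forces
\[
\min\{n_1,n_2\}>2^{d_1+d_2-2}R(R+1)(d_1+d_2-1).
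\]
That theorem was applied to Manin's conjecture in \cite{Sch2}, and small bidegrees have since been treated by Browning and Hu \cite{BH} and Hochfilzer \cite{Hoc}. If only the Hasse principle is wanted, one may fix one group of variables and apply a theorem on homogeneous forms to the other. Then $n_i$ has to be exponential in $d_i$ for $i=1$ or $i=2$. For a single form of degree $d$, Diao and Wurzinger \cite{DW} need $2^{d+1}-3$ variables. For a general system, Rydin Myerson \cite{RM} needs about $d2^dR$. Over function fields with a large constant field and characteristic greater than $d$, Hase-Liu \cite{HL} has obtained a quadratic bound by cohomological methods.

In the Fano range there are results on average. Following work of Br\"udern and Dietmann \cite{BD} on diagonal forms, Browning, Le Boudec and Sawin \cite{BLS} proved the Hasse principle for almost all Fano hypersurfaces other than cubic surfaces. See also \cite{FY}, where the coefficients lie on a hypersurface. To use a result of this kind on the fibres of a given $X$, one has to know that the vectors $\bG(\bx)$ do not accumulate on the exceptional set. Our second theorem gives this for every exceptional set with a power saving.

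\begin{theorem}\label{values}
For $0<\eps<1$ there is a constant $C(\eps)$ with the following property. Let $\bG$ be a system of $r$ integral forms of degree $d\geq2$ in $n$ variables, with
\begin{equation}\label{hyp}
n-\dim V^*(\bG)\geq r\,d^{\,C(\eps)\log\log 3d}.
\end{equation}
Then there is an $\eta=\eta(\bG,\eps)>0$ such that
\[
\#\{\bz\in\Z^n:|\bz|\leq P,\ \bG(\bz)\in E\}\ll_{\bG,\eps}P^{n-\eta}
\]
for all $P\geq1$ and all $E\subset\Z^r$ with $\#E\leq P^{(1-\eps)rd}$. If $d$ is large in terms of $\eps$ and we ask only for sets with $\#E\leq P^{rd^{1-\eps}}$, then the factor $\log\log3d$ may be omitted from \eqref{hyp}.
\end{theorem}

In particular, under \eqref{hyp} the system $\bG$ takes more than $P^{(1-\eps)rd}$ values on $|\bz|\leq P$ for large $P$. The trivial upper bound is $O(P^{rd})$.

Some limitations should be stated. We do not obtain an asymptotic formula for the number of all points in a box, and we do not improve Birch's theorem for a homogeneous equation. Our hypothesis concerns the coefficient forms and is not implied by the smoothness of $X$. The exponent $\eta$ comes from a compactness argument, and we give no value for it.

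The proof of Theorem \ref{values} uses no exponential sums. The values of $\bG$ at two points $a\bu+b\bv$ and $a'\bu+b'\bv$ of a line determine each other modulo $ab'-a'b$. If $\bG$ takes too few values, these congruences show that the restrictions of $\bG$ to lines are even fewer, in a suitable sense. Passing to lines multiplies the number of forms by $d+1$. After $O_\eps(\log\log d)$ such steps the forms would be badly distributed to a single modulus smaller than the variables, which their algebraic independence rules out. The doubly logarithmic number of steps is due to Lemma \ref{key}.

Several ingredients have known antecedents. Congruences of this type are familiar from the study of pseudo-polynomials \cite{Hall}. Lemma \ref{moduli} is in the spirit of Gallagher's larger sieve \cite{Gal}, and entropy has also been combined with sieves in \cite{CMPSY}. Gluing copies of a configuration is a standard device in work on the Kakeya problem \cite{KT}. The pigeonhole step in Lemma \ref{key} is the conditioning argument of \cite{Mon,RT}. The use of a variance over the coefficients follows \cite{BD,BLS}. We need a power saving there, as well as systems and cubic surfaces, so we give that argument in full.

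We write $e(\alpha)=e^{2\pi i\alpha}$, and $|\cdot|$ is the euclidean norm. Section 2 sets up a notion of dimension that keeps track of exponents. Section 3 contains the main inequality, from which Theorem \ref{values} is deduced in section 4. After two lemmas on lattices in section 5, we apply the circle method on average over the coefficients in section 6. The last section completes the proof of Theorem \ref{main}.

\section{Coarse dimension}

In sections 2 to 4 we fix $d\geq2$ and put $D=d+1$. Suppose we are given real numbers $P_\nu\to\infty$ and finite sets $E_\nu\subset\Z^r$. Fix a non-principal ultrafilter. Let $\Z^*$ be the ultrapower of $\Z$, and let $P$ and $E$ be the objects defined by the two sequences. An internal set $S=\prod S_\nu$ has \emph{coarse dimension}
\[
\delta(S)=\lim_\nu\frac{\log\#S_\nu}{\log P_\nu},
\]
where the limit is taken along the ultrafilter. We use a countable language of internal relations which contains the ring operations, the order, $E$, and the constants $\lfloor P^s\rfloor$ for rational $s\geq0$. All tuples below are finite, with entries in $\Z^*$ bounded by a fixed power of $P$.

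For tuples $u$ and $B$, let $\delta(u/B)$ be the infimum of $\delta(S)$ over the $B$-definable sets $S$ containing $u$. After a countable enlargement of the language the following facts hold; see \cite[\S2]{Hru} and \cite[\S2.1]{BB}.

\smallskip
(D1) The number $\delta(u/B)\geq0$ depends only on the type of $(u,B)$. It does not increase when $B$ is enlarged, it is zero if $u$ is definable over $B$, and
\[
\delta(u,v/B)=\delta(u/v,B)+\delta(v/B).
\]

(D2) Every non-empty $B$-definable set $S$ contains a tuple $u$ with $\delta(u/B)=\delta(S)$. Given $u$, $B$ and $B'$, there is a tuple $u'$ of the same type as $u$ over $B$ with $\delta(u'/B,B')=\delta(u/B)$.

\smallskip
Thus $\delta$ obeys the basic rules of conditional entropy. Applying (D2) repeatedly, with $B'$ consisting of the tuples already chosen, we obtain \emph{independent copies} of $u$ over $B$. We call $u$ \emph{independent} of $T$ if $\delta(u/T)=\delta(u)$. If so, and if $f$ and $g$ are definable over $(u,T_0)$ for a subtuple $T_0$ of $T$, then
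\begin{equation}\label{drop}
\delta(f/g,T)=\delta(f/g,T_0).
\end{equation}
Indeed, (D1) gives $\delta(T/u,T_0)=\delta(T/T_0)$. Hence $\delta(T/f,g,T_0)=\delta(T/g,T_0)$, which is equivalent to \eqref{drop}.

An integer has \emph{size} $\sigma$ if its absolute value is at most $P^s$ for every rational $s>\sigma$. A vector has size $\sigma$ if its entries do. All sizes will be rational. A tuple whose entries have been assigned sizes is \emph{generic over} $B$ if its dimension over $B$ is the sum of these sizes, which is the largest possible value. Every part of a generic tuple is generic over the rest. Moduli are always positive. We write $[Z]_q$ for the vector of least residues of $Z$ modulo $q$, and $[Z]_\bm$ for the list of such vectors if $\bm$ is a tuple of moduli. By the divisor bound, a divisor of a non-zero integer $m$ has dimension $0$ over $m$.

\begin{lemma}\label{moduli}
Let $q$ be a modulus of size $\tau>0$ which is generic over $B$.

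i) The squarefull part of $q$ has size $0$. So has $\gcd(q,m)$, for every non-zero $m$ definable over $B$.

ii) Let $Z$ be a vector of size $M\tau$, where $M$ is a positive integer. If $q$ is generic over $(Z,B)$, then $\delta([Z]_q/q,B)\geq\delta(Z/B)/M$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be rational. Among the positive integers up to $P^s$, a proportion $O(P^{-\eps/2})$ have squarefull part, or greatest common divisor with $m$, larger than $P^\eps$. If $\tau<s<\tau+\eps/2$, these form a $B$-definable set of dimension less than $\tau$. This proves i).

For ii), take independent copies $q_1,\ldots,q_M$ of $q$ over $(Z,B)$. By i), their least common multiple exceeds $P^s$ for every $s<M\tau$. So $Z$ has dimension $0$ over the $q_i$ and the $[Z]_{q_i}$, and
\[
\delta(Z/B)=\delta(Z/B,q_1,\ldots,q_M)\leq\sum_{i}\delta([Z]_{q_i}/q_i,B)=M\,\delta([Z]_q/q,B).\qedhere
\]
\end{proof}

From now on a \emph{system} is a list $\bG$ of forms of degree $d$ with coefficients in $\Z$. Let $\rk\bG$ be the least codimension of the locus $\nabla(\lambda\cdot\bG)=0$, as $\lambda$ runs over the non-zero complex vectors. Each of these loci lies in $V^*(\bG)$. Hence $\rk\bG\geq n-\dim V^*(\bG)$ for a system in $n$ variables.

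\begin{lemma}\label{one}
Let $\bG$ consist of $r$ forms, with $\rk\bG\geq r$. Let $(\bz,q)$ be generic, where $\bz$ has size $\sigma$, the modulus $q$ has size $\tau$, and $0<\tau\leq\sigma$. Then $\delta([\bG(\bz)]_q/q)=r\tau$.
\end{lemma}

\begin{proof}
The variety $V^*(\bG)$ is the union of a family of loci of codimension at least $r$, parametrised by $\P^{r-1}$. So some $r\times r$ minor $J$ of the Jacobian matrix is a non-zero polynomial, and $J(\bz)\neq0$ because $\bz$ is generic. Let $q'$ be the product of the primes that divide $q$ exactly once and do not divide $J(\bz)$. Then $\delta(q'/q)=0$, and $q/q'$ has size $0$ by Lemma \ref{moduli}.

By B\'ezout's theorem, $\bG$ takes any given value modulo a prime $p$ at no more than $d^rp^{n-r}$ points where $J\neq0$. The Chinese remainder theorem and the divisor bound now give $\delta(\bz/[\bG(\bz)]_q,q)\leq n\sigma-r\tau$. Since $\delta(\bz/q)=n\sigma$, the lemma follows from (D1).
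\end{proof}

Next we restrict a system to lines. Expand $\bG(a\bu+b\bv)$ as a vector of binary forms in $(a,b)$. Let $\bG'$ be the system of all their coefficients. It consists of $rD$ forms of degree $d$ in $\ell=(\bu,\bv)$.

\begin{lemma}\label{rank}
One has $\rk\bG'\geq\rk\bG$.
\end{lemma}

\begin{proof}
Let $\bG_j$ be the coefficient of $a^{d-j}b^j$, and let $H=\sum_j\lambda_j\cdot\bG_j$ with the $\lambda_j$ not all zero. Choose $s\in\C$ such that $\lambda=\sum_j\binom djs^j\lambda_j\neq0$. Then $H(\bu,s\bu)=\lambda\cdot\bG(\bu)$. So the cone $\nabla H=0$ meets the subspace $\bv=s\bu$ in a set of codimension at least $\rk\bG$ in that subspace. Every component of the cone contains the origin. By the affine dimension theorem it therefore has codimension at least $\rk\bG$.
\end{proof}

A \emph{parameter of size} $\beta$ is a pair $t=(a,b)$ of coprime integers in $[\lfloor P^\beta\rfloor,2\lfloor P^\beta\rfloor]$. We write $\ell(t)=a\bu+b\bv$. Distinct parameters $t,t'$ satisfy $\det(t,t')\neq0$. We shall use two elementary facts.

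\smallskip
(L1) If $q\mid\det(t,t')$, then $t'$ is a unit multiple of $t$ modulo $q$. Hence $[\bG(\ell(t))]_q$ and $[\bG(\ell(t'))]_q$ are definable from each other over $(t,t',q)$.

(L2) Given distinct parameters $t_0,\ldots,t_d$, the values $\bG(\ell(t_j))$ determine $\bG'(\ell)$. If $q$ is generic over the $t_j$, then $[\bG'(\ell)]_q$ has dimension $0$ over $q$, the $t_j$ and the $[\bG(\ell(t_j))]_q$. This follows by applying Lemma \ref{moduli}\,i) to the Vandermonde determinant.

\begin{lemma}\label{line}
Let $\bz$ have size $\sigma$ and be generic over $B$, and let $0<\beta\leq\sigma/2$. Then $\bz=\ell(t)$ for some $\ell$ of size $\sigma-\beta$ and some parameter $t$ of size $\beta$, such that $(\ell,t)$ and $(\bz,t)$ are both generic over $B$.
\end{lemma}

\begin{proof}
Choose $t=(a,b)$ generic over $(\bz,B)$, and then a vector $\bw$ of size $\sigma-2\beta$ generic over $(\bz,t,B)$. Write $\bz=a\bu_0+b\bv_0$ with the entries of $\bu_0$ in $[0,b)$, and put $\ell=(\bu_0+b\bw,\bv_0-a\bw)$. This has size $\sigma-\beta$. Since $(\ell,t)$ determines $(\bz,t,\bw)$, its dimension over $B$ is $2n(\sigma-\beta)+2\beta$, where $n$ is the length of $\bz$.
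\end{proof}

\section{A lemma on congruent points of a line}

Fix a size $\tau>0$ for the moduli. Let $\bG$ be a system of $r$ forms and let $\sigma$ be a size. We say that $(\bG,\sigma)$ has \emph{depth} $j$ if
\[
\rk\bG\geq rD^j\quad\text{and}\quad\sigma\geq(j+1)\tau.
\]
If this holds and $j\geq1$, then $(\bG',\sigma-\tau)$ has depth $j-1$ by Lemma \ref{rank}.

For $k\geq1$ let $c_j(k)\in[0,1]$ be the least number such that
\begin{equation}\label{defc}
\delta\big([\bG(\bz)]_q\,/\,[\bG(\bz)]_\bm,\bm,q\big)\geq(1-c_j(k))\,r\tau
\end{equation}
whenever $(\bG,\sigma)$ has depth $j$, the vector $\bz$ has size $\sigma$, the tuple $\bm$ consists of fewer than $k$ moduli, and $(\bz,\bm,q)$ is generic. Systems with any number of forms and variables are allowed here. By Lemma \ref{one} we have
\begin{equation}\label{start}
c_j(1)=0\qquad(j\geq0).
\end{equation}
The next lemma compares $k$ moduli with a number $k'$ of moduli which need only be somewhat larger than $k^2/D$.

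\begin{lemma}\label{key}
For all positive integers $j,k,k',h$ one has
\[
2c_j(k)\leq c_{j-1}(k)+c_{j-1}(k')+\frac kh+\frac{hk}{k'D}.
\]
\end{lemma}

\begin{proof}
Let $\bG,\bz,\bm,q$ be as in the definition of $c_j(k)$, and call the left side of \eqref{defc} $\rho$. By Lemma \ref{line} with $\beta=\tau$ we may write $\bz=\ell(t)$, with $(\ell,t,\bm,q)$ generic. Put $g(\cdot)=\bG(\ell(\cdot))$ and $Z=\bG'(\ell)$.

We first construct further points on the line. Let $\bar t$ be the class of $t$ in $\P^1(\Z^*/q\Z^*)$, coded by its least representative. Then $\delta(\bar t/q)\leq\tau$, so $\delta(t/\ell,\bm,q,\bar t)\geq\tau$. By (D2) there is a parameter $t'$ of the same type as $t$ over $(\ell,\bm,q,\bar t)$, with $\delta(t'/\ell,\bm,q,t)\geq\tau$. In particular $t'\neq t$, and $q$ divides the non-zero integer $\det(t,t')$. Thus $\delta(q/t,t')=0$, and
\[
2\tau\leq\delta(q,t'/\ell,\bm,t)=\delta(t'/\ell,\bm,t)\leq\delta(t'/t)=\delta(q,t'/t)\leq2\tau.
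\]
So equality holds throughout. Take independent copies $(q_1,t_1),\ldots,(q_h,t_h)$ of $(q,t')$ over $(\ell,\bm,t)$, and let $T=(\bm,t,q_1,t_1,\ldots,q_h,t_h)$. By the equalities just found, $\ell$ is independent of $T$, and
\begin{equation}\label{gen}
(\ell,\bm,t,t_1,\ldots,t_{i-1},q_i)\quad\text{is generic for }1\leq i\leq h.
\end{equation}

Put
\[
V=[g(t)]_\bm,\quad V_i=[g(t_i)]_\bm,\quad W_i=(V_1,\ldots,V_{i-1}),\quad U_i=[g(t)]_{q_i}.
\]
Both $(\ell,\bm,t,q_i)$ and $(\ell,\bm,t_i,q_i)$ have the same type as $(\ell,\bm,t,q)$. By (L1), $U_i$ and $[g(t_i)]_{q_i}$ determine each other over $T$. Therefore
\begin{equation}\label{both}
\delta(U_i/V,T)\leq\rho\quad\text{and}\quad\delta(U_i/V_i,T)\leq\rho.
\end{equation}
The differences $\delta(V/W_i,T)-\delta(V/V_i,W_i,T)$ telescope, and their sum is at most $\delta(V/T)\leq kr\tau$. We fix an index $i$ for which the difference is at most $kr\tau/h$.

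Write $\delta'$ for dimension over $(W_i,T)$. By (D1),
\[
\delta'(U_i,V,V_i)+\delta'(U_i)\leq\delta'(U_i,V)+\delta'(U_i,V_i).
\]
Expanding the terms, and using \eqref{both} and the choice of $i$, we get
\[
\delta'(U_i)+\delta'(U_i/V,V_i)\leq2\rho+\delta'(V)-\delta'(V/V_i)\leq2\rho+kr\tau/h.
\]
The tuples $V$, $V_i$ and $W_i$ are definable over $([Z]_\bm,T)$. Put $\bt=(t_1,\ldots,t_{i-1})$, and use \eqref{drop} to discard the entries of $T$ that are not needed. This gives
\begin{equation}\label{sum}
\rho_1+\rho_2\leq2\rho+kr\tau/h,
\end{equation}
where
\[
\rho_1=\delta(U_i/W_i,\bm,\bt,q_i,t),\qquad\rho_2=\delta(U_i/[Z]_\bm,\bm,q_i,t).
\]

Next we pass from the value at $t$ to the whole line. Take $D$ independent copies of $t$ over $(\ell,\bm,\bt,q_i)$. By \eqref{gen} they are generic over that tuple. The tuples $W_i$ and $[Z]_\bm$ are definable over it, so each copy gives the same numbers $\rho_1$ and $\rho_2$ as $t$ does. By (L2) and \eqref{drop} we obtain
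\begin{equation}\label{whole}
\delta([Z]_{q_i}/W_i,\bm,\bt,q_i)\leq D\rho_1,\qquad\delta([Z]_{q_i}/[Z]_\bm,\bm,q_i)\leq D\rho_2.
\end{equation}
The system $\bG'$ has $rD$ forms, and $(\bG',\sigma-\tau)$ has depth $j-1$. So the second inequality shows that
\begin{equation}\label{rho2}
\rho_2\geq(1-c_{j-1}(k))\,r\tau.
\end{equation}

Finally, let $\bm'$ consist of $k'$ independent copies of $q_i$ over $(\ell,\bm,\bt)$. Since $\delta(W_i/\bm)\leq hkr\tau$, the first inequality in \eqref{whole} gives
\[
\delta([Z]_{\bm'}/\bm')=\delta([Z]_{\bm'}/\bm',\bm,\bt)\leq hkr\tau+k'D\rho_1.
\]
On the other hand $(\ell,\bm')$ is generic. Adding the moduli one at a time, we see that the left side is at least $k'(1-c_{j-1}(k'))rD\tau$. Hence
\[
\rho_1\geq\Big(1-c_{j-1}(k')-\frac{hk}{k'D}\Big)r\tau.
\]
Inserting this and \eqref{rho2} into \eqref{sum} bounds $2(1-\rho/(r\tau))$ by the right side of the asserted inequality.
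\end{proof}

\section{The values of a system of forms}

We begin by solving the recursion of Lemma \ref{key}. Let $0<\theta\leq1/4$, and put
\[
\theta_i=\theta^{(3/2)^i},\qquad k_i=\lceil\theta_iD\rceil\qquad(i\geq0).
\]
Let $I$ be the least index with $k_I=1$. For $i<I$ we have $k_i\leq2\theta_iD$. Lemma \ref{key} with $h=\lceil k_i\theta_i^{-1/4}\rceil$ then gives
\[
2c_j(k_i)\leq c_{j-1}(k_i)+c_{j-1}(k_{i+1})+9\theta_i^{1/4}.
\]
By \eqref{start} and induction on $j$ it follows that
\[
c_j(k_i)\leq9\sum_{l\geq i}\theta_l^{1/4}+2^{I-i}(3/4)^j\qquad(j\geq0,\ 0\leq i\leq I).
\]
The sum tends to $0$ with $\theta$. Also $I\leq1+\log^+(\log D/\log\theta^{-1})/\log(3/2)$, where $\log^+=\max\{\log,0\}$. As $\log2<6\log(3/2)\log(4/3)$, we have proved the following.

\begin{lemma}\label{level}
For $0<\gamma<1$ there are constants $\theta(\gamma)\in(0,1/4]$ and $J(\gamma)$, independent of $d$ and $\tau$, such that $c_j(\lceil\theta D\rceil)\leq\gamma$ whenever $0<\theta\leq\theta(\gamma)$ and
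\[
j\geq J(\gamma)+6\log^+\big(\log D/\log\theta^{-1}\big).
\]
\end{lemma}

This controls $\bG(\bz)$ only to a combined modulus which is a small power of $|\bG(\bz)|$. We now show that this is enough to control the values themselves. Fix $0<\eps<1$, and put $\theta=\theta(\eps/2)$ and $k=\lceil\theta D\rceil$, so that $k\leq D/2$. By Lemma \ref{level} there is a positive integer $J\ll_\eps\log\log3d$ with $c_J(k)\leq\eps/2$ for every $\tau$. Let
\[
M=\max\{J+1,\lceil4/(\theta\eps)\rceil\}.
\]
For a system $\bG$ of $r$ forms and a generic vector $\bz$ of size $\sigma>0$, define the \emph{defect} $\Delta(\bG,\bz)\in[0,1]$ by
\[
\delta(\bG(\bz))=(1-\Delta(\bG,\bz))\,rd\sigma.
\]

\begin{lemma}\label{gain}
Suppose that $\rk\bG\geq rD^J$ and $\Delta(\bG,\bz)\geq\eps$. Then there is a generic vector $\ell$ of positive size with
\[
\Delta(\bG',\ell)\geq\Delta(\bG,\bz)+\frac{\theta\eps}{8M}.
\]
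\end{lemma}

\begin{proof}
Write $\Delta=\Delta(\bG,\bz)$ and $\tau=\sigma/M$. Then $(\bG,\sigma)$ has depth $J$. Lemma \ref{line} with $\beta=\tau/2$ gives $\bz=\ell(t)$, where $\ell$ is generic of size $\sigma'=\sigma-\tau/2$. Let $T=(t_0,\ldots,t_d)$ consist of independent copies of $t$ over $\ell$. Put $\bz_j=\ell(t_j)$ and $Z_j=\bG(\bz_j)$. Then $\ell$ is independent of $T$, and $(\bz_j,t_j)$ has the type of $(\bz,t)$. By \eqref{drop}, each $\bz_j$ is generic over $T$.

The moduli $q_{ij}=|\det(t_i,t_j)|$ have size $\tau$. Given $t_j$ and $q_{ij}$, there are at most four possibilities for $t_i$. Hence $(\bz_j,q_{0j},\ldots,q_{j-1,j})$ is generic. For $i<j$ let $B_{ij}$ consist of the moduli $q_{0j},\ldots,q_{i-1,j}$ and the residues of $Z_j$ to these moduli. Put
\[
\rho_{ij}=\delta([Z_j]_{q_{ij}}/q_{ij},B_{ij}).
\]
By (L1), the residue $[Z_j]_{q_{ij}}$ is definable over $(Z_i,T)$. Using (L2), (D1) and \eqref{drop}, we find that
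\begin{equation}\label{chain}
\delta(\bG'(\ell))\leq\sum_{j=0}^d\delta(Z_j/Z_0,\ldots,Z_{j-1},T)\leq D(1-\Delta)rd\sigma-\sum_{i<j}\rho_{ij}.
\end{equation}

The vector $Z_j$ has size $dM\tau$, and $\delta(Z_j/B_{ij})\geq(1-\Delta)rd\sigma-dr\tau$. So Lemma \ref{moduli}\,ii) gives
\[
\rho_{ij}\geq(1-\Delta-1/M)\,r\tau
\]
for each of the $dD/2$ pairs $i<j$. If $i<k$, then \eqref{defc} gives $\rho_{ij}\geq(1-\eps/2)r\tau$, which is better by at least $\eps r\tau/2$. There are at least $k(D-k)\geq\theta dD/2$ such pairs. Thus \eqref{chain} yields
\begin{align*}
\delta(\bG'(\ell))&\leq rDd\Big((1-\Delta)\sigma-\frac\tau2\Big(1-\Delta-\frac1M+\frac{\theta\eps}2\Big)\Big)\\
&\leq rDd\Big((1-\Delta)\sigma'-\frac{\theta\eps\tau}8\Big).
\end{align*}
Since $\tau\geq\sigma'/M$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{values}]
Let $N=\lceil8M/(\theta\eps)\rceil$. Then $N+J\ll_\eps\log\log3d$, so \eqref{hyp} with a suitable $C(\eps)$ implies $\rk\bG\geq rD^{N+J}$.

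Suppose that the first assertion fails. Then there are $P_\nu\to\infty$ and sets $E_\nu$ with $\#E_\nu\leq P_\nu^{(1-\eps)rd}$, such that at least $P_\nu^{n-1/\nu}$ vectors $|\bz|\leq P_\nu$ have $\bG(\bz)\in E_\nu$. Use these sequences in section 2. By (D2) there is a generic $\bz$ of size $1$ with $\bG(\bz)\in E$, and so $\Delta(\bG,\bz)\geq\eps$. By Lemma \ref{rank} we may apply Lemma \ref{gain} $N$ times in succession. This produces a defect larger than $1$, which is impossible.

If the second assertion fails, the same construction gives a generic $\bz$ of size $1$ with $\delta(\bG(\bz))\leq rd^{1-\eps}$. For large $d$, apply Lemma \ref{level} with $\gamma=1/2$ and with $D^{-\eps/2}$ in place of $\theta$. It gives a depth $j\ll_\eps1$ with $c_j(\lceil D^{1-\eps/2}\rceil)\leq1/2$. For a suitable $C(\eps)$ we have $\rk\bG\geq rD^j$. Take $\lceil D^{1-\eps/2}\rceil$ moduli of size $\tau=1/(j+1)$, generic over $\bz$. Then \eqref{defc} shows that $\delta(\bG(\bz))\geq rD^{1-\eps/2}/(2j+2)$. For large $d$ this is again a contradiction.
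\end{proof}

\section{Two lemmas from the geometry of numbers}

We now return to ordinary integers. In this section and the next we write $n=n_2$ and $k=d_2$, so that $k\geq2$, $n>Rk$ and $n\geq2R+2$. The last inequality allows us to fix $\vartheta$ and $\lambda$ with
\[
\frac1{n-1}<\vartheta,\qquad2\vartheta<\lambda<\frac1R.
\]
Let $Y$ be large, and put $A=Y^\lambda$ and $U=AY^k$. In this section $\by,\by'\in\Z^n$ are primitive vectors of length $\asymp Y$. We write $\nu(\by)=(\by^I)_I\in\Z^K$, which is again primitive.

Call $\by$ \emph{good} if there are $n-1$ linearly independent integral linear forms of length at most $Y^\vartheta$ that vanish at $\by$. For non-proportional $\by$ and $\by'$, let $g$ be the greatest common divisor of the entries of $\by\wedge\by'$, and let $s$ be the sine of the angle between the two vectors. Put $\Gamma(\by,\by')=g/s$. If $\Lambda$ is the primitive lattice of rank two containing both vectors, then $\Gamma(\by,\by')=|\by||\by'|/\det\Lambda$.

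\begin{lemma}\label{count}
Put $\mu_0=(n-1)\vartheta-1>0$. There are $O(Y^{n-\mu_0})$ vectors $\by$ that are not good. For $L\geq1$ there are $O(Y^{2n}L^{2-n})$ pairs with $L\leq\Gamma(\by,\by')<2L$.
\end{lemma}

\begin{proof}
By Schmidt \cite{Schm}, $\Z^n$ has $O(H^n)$ primitive sublattices of rank two and determinant at most $H$. One of determinant $\asymp H\ll Y^2$ contains $O(Y^2/H)$ primitive vectors of length $O(Y)$. Taking $H\asymp Y^2/L$ gives the second assertion.

The lattice dual to $\by^\perp\cap\Z^n$ is the orthogonal projection of $\Z^n$ to $\by^\perp$. If $\by$ is not good, then by Mahler's transference theorem this projection has a non-zero vector of length $O(Y^{-\vartheta})$. So $\by$ lies in a primitive lattice of rank two and determinant $O(Y^{1-\vartheta})$. Summing over dyadic ranges, the number of such $\by$ is $O(Y^2Y^{(1-\vartheta)(n-1)})=O(Y^{n-\mu_0})$.
\end{proof}

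Let $\mathcal E(\by,\by')$ be the set of $(\alpha,\beta)\in[0,1]^2$ for which $\alpha\nu(\by)-\beta\nu(\by')$ is within $1/A$ of a point of $\Z^K$.

\begin{lemma}\label{pairs}
Let $\by$ and $\by'$ be good and non-proportional. Then
\[
\meas\mathcal E(\by,\by)\ll U^{-1},\qquad\meas\mathcal E(\by,\by')\ll\Gamma(\by,\by')U^{-2}.
\]
If $(\alpha,\beta)\in\mathcal E(\by,\by')$, then $\alpha$ is within $O(1/(sU))$ of $g^{-1}\Z$.
\end{lemma}

\begin{proof}
Consider the products $ll'm$, where $l$ and $l'$ are among the short linear forms vanishing at $\by$ and $\by'$ respectively, and $m$ is a monomial of degree $k-2$. They span the space of real forms of degree $k$ vanishing at both points. This is clear in coordinates in which $\by$ and $\by'$ are the first two basis vectors. Their coefficient vectors have length $O(Y^{2\vartheta})=o(A)$.

Let $\bb\in\Z^K$ be within $1/A$ of $\alpha\nu(\by)-\beta\nu(\by')$. Its scalar product with each of these coefficient vectors is an integer which is $o(1)$, and hence zero. Therefore
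\[
\bb=\alpha_0\nu(\by)-\beta_0\nu(\by')
\]
for some real $\alpha_0$ and $\beta_0$. If $\nu(\by)$ and $\nu(\by')$ are proportional modulo a power of a prime $p$, then so are $\by$ and $\by'$. To see this, compare the entries $y_i^{k-1}y_j$ for an index $i$ with $p\nmid y_i$. It follows that the greatest common divisor of the entries of $\nu(\by)\wedge\nu(\by')$ divides $g$, and so $g\alpha_0\in\Z$. As $\nu(\by')$ is primitive, $\alpha_0$ determines $\beta_0$ modulo $1$.

There is a real form of degree $k$ with bounded coefficients that vanishes at $\by'$ and is $\gg sY^k$ at $\by$. Indeed, we may take a suitable linear form vanishing at $\by'$ and multiply it by the $(k-1)$st power of the scalar product with $\by/|\by|$. Pairing with this form gives $\alpha-\alpha_0\ll1/(sU)$. Given $\alpha$, $\alpha_0$ and $\beta_0$, the number $\beta$ lies in an interval of length $O(1/U)$. This proves the assertions about $\mathcal E(\by,\by')$.

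For $\mathcal E(\by,\by)$ we use the products $lm$ with $m$ of degree $k-1$. They show that $\bb$ is an integer multiple of $\nu(\by)$, so that $\alpha-\beta$ is within $O(1/U)$ of an integer.
\end{proof}

\section{The circle method}

For $\bc=(\bc_1,\ldots,\bc_R)\in\R^{RK}$ let $\bff_\bc(\by)=(\bc_i\cdot\nu(\by))_{i\leq R}$ be the corresponding system of forms of degree $k$. We fix the following local data. Implied constants may depend on them, but exponents depend only on $n$, $k$ and $R$.

At the real place we fix a smooth function $w\geq0$ on $\R^n$, with compact support in an open half-space bounded by a hyperplane through the origin, and a compact set $\mathcal U\subset\R^{RK}$. For every $\bc\in\mathcal U$ we require that $\bff_\bc$ is a submersion on the support of $w$ and has a zero at which $w>0$. The push-forward of $w(\bu)\,d\bu$ under $\bff_\bc$ then has a smooth density $\rho_\bc$. Uniformly in $\bc\in\mathcal U$, this density has bounded gradient and satisfies $\rho_\bc(0)\gg1$.

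At the finite places we fix a finite set $\mathcal P$ of primes and a constant $\kappa>0$. For $p\in\mathcal P$ we fix a ball $\Omega_p$ of primitive vectors in $\Z_p^n$. For the other primes $\Omega_p$ is the set of all primitive vectors. Put $\Omega=\prod_p\Omega_p$. Let $\sigma_p(j)$ be $p^{jR}$ times the proportion of $\by\in\Omega_p$ with $\bff_\bc(\by)\equiv0\pmod{p^j}$. We call $\bc\in\Z^{RK}$ \emph{admissible} if $\bc/A\in\mathcal U$ and, for all $j\geq1$,
\begin{equation}\label{adm}
\sigma_p(j)\geq\kappa\quad(p\in\mathcal P),\qquad\sigma_p(j)\geq\tfrac34\ \text{ and }\ \sigma_p(1)\leq\tfrac54\quad(p\notin\mathcal P).
\end{equation}

Define
\[
S_\bc(\balp)=\sum_{\substack{\by\in\Z^n\cap\Omega\\ \by\text{ good}}}w(\by/Y)\,e(\balp\cdot\bff_\bc(\by)),\qquad N(\bc)=\int_{[0,1]^R}S_\bc(\balp)\,d\balp.
\]
Thus $N(\bc)$ is a weighted count of zeros of $\bff_\bc$, of expected order $H=Y^nU^{-R}$. Put $Q=Y^\xi$, where $\xi>0$ is sufficiently small in terms of $n$, $k$ and $R$. Fix a smooth even function $\psi:\R^R\to[0,1]$, supported in $[-2,2]^R$ and equal to $1$ on $[-1,1]^R$. The major arcs are cut out by
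\[
\Psi(\balp)=\sum_{q\leq Q}\ \sum_{\substack{\ba\in\Z^R\\ \gcd(\ba,q)=1}}\psi\big(UQ^{-2}(\balp-\ba/q)\big).
\]
The terms have disjoint supports, so $0\leq\Psi\leq1$. Let
\[
N_0(\bc)=\int_{[0,1]^R}\Psi(\balp)S_\bc(\balp)\,d\balp.
\]

\begin{lemma}\label{var}
One has $\sum_{\bc\in A\mathcal U\cap\Z^{RK}}|N(\bc)-N_0(\bc)|^2\ll A^{RK}H^2Q^{-1}$.
\end{lemma}

\begin{proof}
Choose a Schwartz function $\phi\geq0$ on $\R^K$ whose Fourier transform is supported in the unit ball, such that $\prod_i\phi(\bc_i)\geq1$ on $\mathcal U$. We insert the weight $\prod_i\phi(\bc_i/A)$, extend the sum to all $\bc$, open the square and apply Poisson summation. The sum is then
\[
\ll A^{RK}\sum_{\by,\by'}\meas\big\{(\balp,\bbet):\Psi(\balp)\neq1,\ (\alpha_i,\beta_i)\in\mathcal E(\by,\by')\text{ for }1\leq i\leq R\big\}.
\]
Here $\by$ and $\by'$ are good, and they are proportional only if they are equal. By Lemma \ref{pairs}, the terms with $\by=\by'$ contribute
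\[
\ll Y^nU^{-R}=H^2Y^{R\lambda+Rk-n}\leq H^2Y^{R\lambda-1}\leq H^2Q^{-1}
\]
to the inner sum.

If $\Gamma(\by,\by')\leq Q$, then $g\leq Q$ and $1/s\leq Q$. Lemma \ref{pairs} then forces $\Psi(\balp)=1$, so these pairs contribute nothing. By Lemmas \ref{count} and \ref{pairs}, the pairs with $L\leq\Gamma(\by,\by')<2L$ contribute $O(H^2L^{R+2-n})$. Since $n\geq R+3$, the sum over dyadic $L\geq Q$ is $O(H^2Q^{-1})$.
\end{proof}

Next we evaluate $N_0(\bc)$. For $\bv\in\Z^R$ put $c_q(\bv)=\sum_\ba e(\ba\cdot\bv/q)$, the sum being over $\ba$ modulo $q$ with $\gcd(\ba,q)=1$. Then
\[
\int_{[0,1]^R}\Psi(\balp)e(\balp\cdot\bv)\,d\balp=Q^{2R}U^{-R}\,\widehat\psi(Q^2\bv/U)\sum_{q\leq Q}c_q(\bv).
\]
Let $\mathcal A_q=\mathcal A_q(\bc)$ be the mean value of $c_q(\bff_\bc(\by))$ over $\by\in\Omega$, and put $\mathfrak S=\sum_{q\leq Q}\mathcal A_q$.

By Lemma \ref{count}, removing the condition that $\by$ is good changes $N_0(\bc)$ by $O(HQ^{O(1)}Y^{-\mu_0})$. The function $w(\bu)\widehat\psi(Q^2\bff_{\bc/A}(\bu))$ has gradient $O(Q^2)$. We sort the $\by$ into residue classes, detect primitivity by M\"obius inversion, and replace the sums by integrals. The error is $O(HQ^{O(1)}Y^{-1})$, and the main term is $\operatorname{vol}(\Omega)H\mathfrak S\mathfrak J$, where
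\[
\mathfrak J=Q^{2R}\int w(\bu)\,\widehat\psi(Q^2\bff_{\bc/A}(\bu))\,d\bu=\int\widehat\psi(\bv)\rho_{\bc/A}(\bv/Q^2)\,d\bv=\rho_{\bc/A}(0)+O(Q^{-2}).
\]
As $\xi$ is small, we obtain the following.

\begin{lemma}\label{major}
For $\bc\in A\mathcal U\cap\Z^{RK}$ one has $N_0(\bc)=\operatorname{vol}(\Omega)H\mathfrak S\mathfrak J+O(HQ^{-1})$, with $\mathfrak J\gg1$.
\end{lemma}

It remains to bound $\mathfrak S$ away from zero. For cubic surfaces the singular series need not converge absolutely, so we multiply it by a mollifier.

\begin{lemma}\label{series}
All but $O(A^{RK}Q^{-1/50})$ admissible $\bc$ satisfy $|\mathfrak S|\gg Q^{-3/50}$.
\end{lemma}

\begin{proof}
The function $q\mapsto\mathcal A_q$ is multiplicative, and $\sum_{0\leq i\leq j}\mathcal A_{p^i}=\sigma_p(j)$. As a function of $\bc$, each $\mathcal A_q$ is a combination of characters of exact order $q$. So these functions are orthogonal for distinct $q$. The mean of $|\mathcal A_q|^2$ over $\bc$ modulo $q$ is the sum, over $\ba$ and $\bb$ coprime to $q$, of the proportion of $(\by,\by')\in\Omega^2$ with
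\[
a_i\nu(\by)\equiv b_i\nu(\by')\pmod q\qquad(1\leq i\leq R).
\]
These congruences determine $\bb$ in terms of $\ba$, $\by$ and $\by'$. They also force $\by$ and $\by'$ to be proportional modulo $q$. Hence the mean is $O(q^{R+1-n})=O(q^{-2})$.

Let $\E$ denote the average over the integer points of a cube of side $\asymp A$ containing $A\mathcal U$. For small $\xi$ it follows that
\begin{equation}\label{mean}
\E|\mathcal A_q|^2\ll q^{-2}\quad(q\leq Q^3),\qquad\E\Big|\sum_{L<q\leq Q}\epsilon_q\mathcal A_q\Big|^2\ll L^{-1}\quad(\tfrac12\leq L\leq Q),
\end{equation}
for any constants $\epsilon_q$ with $|\epsilon_q|\leq1$.

Put $\mathcal B_l=\mu(l)\mathcal A_l$ if $l$ has no prime factor in $\mathcal P$, and $\mathcal B_l=0$ otherwise. Let $\mathfrak B=\sum_{l\leq Q}\mathcal B_l$. Let $\mathcal C_m$ be the sum of $\mathcal A_q\mathcal B_l$ over the factorisations $m=ql$ in which neither factor is divisible by a prime power larger than $Q$. Then $\mathcal C_m$ is multiplicative and finitely supported, and
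\[
\mathfrak S\mathfrak B=\sum_{m\leq Q}\mathcal C_m+\mathcal R,\qquad\mathcal R=\sum_{\substack{q,l\leq Q\\ ql>Q}}\mathcal A_q\mathcal B_l.
\]
In $\mathcal R$ we sum over $q$ first when $l\leq Q^{1/2}$, and over $l$ first in the remaining range. Cauchy's inequality and \eqref{mean} give
\[
\E|\mathcal R|\ll\sum_{l\leq Q^{1/2}}l^{-1}(l/Q)^{1/2}+\sum_{q\leq Q}q^{-1}Q^{-1/4}\ll Q^{-1/5}.
\]
Similarly $\E|\mathfrak B|\ll1$, and $\E|\mathcal C_m|\ll m^{-9/10}$ for $m\leq Q^3$. Since $\mathcal C_p=0$ for $p\notin\mathcal P$, the function $\mathcal C_m$ is supported on a fixed set with $O(L^{1/2})$ elements up to $L$. Thus
\[
\Sigma_1=\sum_{m\leq Q}|\mathcal C_m|\quad\text{and}\quad\Sigma_2=\sum_{Q<m\leq Q^3}|\mathcal C_m|
\]
have means $O(1)$ and $O(Q^{-2/5})$. Apart from $O(A^{RK}Q^{-1/50})$ vectors $\bc$, we therefore have
\[
|\mathfrak B|,\ \Sigma_1\leq Q^{1/50}\qquad\text{and}\qquad|\mathcal R|,\ \Sigma_2\leq Q^{-1/10}.
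\]

Consider an admissible $\bc$ with these properties, and put $\Sigma_3=\sum_{m>Q}|\mathcal C_m|$. If $\mathcal C_m\neq0$, then every prime power dividing $m$ is at most $Q^2$. If also $m>Q$, then $m=m'm''$ with coprime factors and $Q<m'\leq Q^3$. Hence $\Sigma_3\leq\Sigma_2(\Sigma_1+\Sigma_3)$, which gives $\Sigma_3\ll Q^{-4/50}$.

Write $\sum_m\mathcal C_m=\prod_{p\leq Q}\chi_p$, and let $p^j$ be the largest power of $p$ up to $Q$. By \eqref{adm}, we have $\chi_p=\sigma_p(j)\geq\kappa$ for $p\in\mathcal P$, and $\chi_p=\sigma_p(j)(2-\sigma_p(1))\geq1/2$ otherwise. Every $\chi\geq1/2$ satisfies $\chi\geq(1+|\chi-1|)^{-2}$. It follows that
\[
\sum_m\mathcal C_m\gg(\Sigma_1+\Sigma_3)^{-2}\gg Q^{-2/50}.
\]
This dominates $\Sigma_3$ and $\mathcal R$. So $|\mathfrak S\mathfrak B|\gg Q^{-2/50}$, and the lemma follows.
\end{proof}

By Lemma \ref{var} we have $|N(\bc)-N_0(\bc)|\leq HQ^{-1/4}$ for all but $O(A^{RK}Q^{-1/2})$ vectors $\bc$. Lemmas \ref{major} and \ref{series} then give $N(\bc)\gg HQ^{-3/50}$ for all but $O(A^{RK}Q^{-1/50})$ admissible $\bc$. We record the consequence that we need.

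\begin{lemma}\label{almostall}
There is an $\omega\in(0,1)$, depending only on $n$, $k$ and $R$, with the following property. For all but $O(A^{RK-\omega})$ admissible $\bc$, the system $\bff_\bc$ has a zero $\by\in\Z^n\cap\Omega$ with $w(\by/Y)>0$.
\end{lemma}

\section{Conclusions}

Before proving Theorem \ref{main} we need a criterion for \eqref{adm} at large primes. Let $\mathcal I\subset\A^{RK}_\Z\times\P^{n_2-1}$ be the scheme of pairs $(\bc,\by)$ such that $\bff_\bc(\by)=0$ and the Jacobian matrix of $\bff_\bc$ at $\by$ has rank less than $R$. For $\by=(1,0,\ldots,0)$ the first condition says that $R$ of the coefficients vanish. The second then says that an $R\times(n_2-1)$ matrix of other coefficients has rank less than $R$. So over $\Q$ the scheme $\mathcal I$ has codimension $R+(n_2-R)=n_2$, and dimension $RK-1$.

Let $\mathcal D\subset\A^{RK}_\Z$ be the closed set over which the fibre of $\mathcal I$ has positive dimension. By the above, its generic fibre has codimension at least $2$.

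Suppose that $\bc$ does not lie on $\mathcal D$ modulo $p$. Then $\bff_\bc$ defines a complete intersection over $\mathbb F_p$, of dimension $n_2-1-R\geq2$, with finitely many singular points. It is geometrically connected and normal, and hence geometrically integral. By the Lang--Weil estimate \cite{LW}, both the number of its affine points and the number of non-singular ones are $p^{n_2-R}(1+O(p^{-1/2}))$. By Hensel's lemma, the conditions in \eqref{adm} for $p\notin\mathcal P$ therefore hold once $p$ is large in terms of $R$, $d_2$ and $n_2$.

We shall also use Ekedahl's sieve \cite{Eke}, in the following form; see \cite[Lemma 21]{PS}. Let $\mathcal Z\subset\A^{n_1}_\Z$ be closed, with generic fibre of codimension at least $2$. Then the upper density of the $\bx\in\Z^{n_1}$ that lie on $\mathcal Z$ modulo some prime $p>L$ tends to $0$ as $L\to\infty$.

\begin{proof}[Proof of Theorem \ref{main}]
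Take $\omega$ from Lemma \ref{almostall} and put $\eps=\omega/(2RK)$. Choose $C$ so large that the hypothesis implies both $n_1-\dim V^*(\bG)>R$ and \eqref{hyp}, with $r=RK$, $d=d_1$ and $n=n_1$. By \eqref{coef}, the fibre of $X$ over $\bx$ is defined by $\bff_{\bG(\bx)}$.

The map $\bG:\A^{n_1}\to\A^{RK}$ is smooth outside $V^*(\bG)$. Hence $\mathcal Z=\bG^{-1}(\mathcal D)$ has generic fibre of codimension at least $2$. For the same reason, the pairs $(\bx,\by)$ with $(\bG(\bx),\by)\in\mathcal I$ form a set of codimension greater than $R$, which is nowhere dense in $X^\circ$.

Let points $(\bx_v,\by_v)\in X^\circ(\Q_v)$ be given for all places $v$. We wish to approximate them at the real place and at the primes of a finite set $\mathcal P$. By the implicit function theorem we may move them slightly, so that $\by_v$ is a non-singular zero of $\bff_{\bG(\bx_v)}$. We take $\bx_p$ and $\by_p$ integral and primitive. We enlarge $\mathcal P$ so that the criterion above applies to all $p\notin\mathcal P$, and so that $\#\mathcal Z(\mathbb F_p)<p^{n_1}$ for these primes.

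Choose $w$ supported in a small ball around $\by_\infty$, with $w(\by_\infty)>0$. Then choose a small compact neighbourhood $\mathcal U$ of $\bG(\bx_\infty)$, so that the requirements of section 6 hold, and a small box $\mathcal X_\infty$ around $\bx_\infty$ with $\bG(\mathcal X_\infty)\subset\mathcal U$. For $p\in\mathcal P$ let $\Omega_p$ be a small ball around $\by_p$. By Hensel's lemma there are a small ball $\mathcal X_p$ around $\bx_p$ and a constant $\kappa>0$ such that $\sigma_p(j)\geq\kappa$ for all $j$, whenever $\bc\in\bG(\mathcal X_p)$.

Let $P$ be large and $A=P^{d_1}$. Consider the integer vectors $\bx\in P\mathcal X_\infty$ that belong to $\mathcal X_p$ for all $p\in\mathcal P$ and do not lie on $\mathcal Z$ modulo any other prime. For each of them $\bG(\bx)$ is admissible. Since $\#\mathcal Z(\mathbb F_p)\ll p^{n_1-2}$, the Chinese remainder theorem and Ekedahl's sieve show that there are $\gg P^{n_1}$ such vectors.

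Let $E$ be the exceptional set in Lemma \ref{almostall}. For large $P$ we have
\[
\#E\leq A^{RK-\omega/2}=P^{(1-\eps)RKd_1}.
\]
By Theorem \ref{values}, applied with a constant multiple of $P$, only $O(P^{n_1-\eta})$ of our vectors satisfy $\bG(\bx)\in E$. For each of the remaining $\gg P^{n_1}$ vectors there is a $\by\in\Z^{n_2}\cap\Omega$ with $w(\by/Y)>0$ and $F_i(\bx;\by)=0$ for all $i$. The point $(\bx,\by)$ lies on $X^\circ$, because $\bff_{\bG(\bx)}$ is a submersion at $\by$. All the neighbourhoods may be taken arbitrarily small, so this point approximates the given local points as closely as we wish. This proves the theorem.
\end{proof}

\end{document}
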